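\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eu}{\mathrm e}
\newcommand{\lam}{\lambda}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sq}{\mathbin{\square}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Counting triangle-free graphs on both sides of the critical window}
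\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give asymptotic formulas for the number of triangle-free graphs with $n$ vertices and $m$ edges when $m\ge Cn^{3/2}$ and when $m\le cn^{3/2}$, for absolute constants $c,C>0$. Such formulas were known for $m\ge\frac{13}{56}n^{3/2}\sqrt{\log n}$, by Jenssen, Perkins and Potukuchi, and for $m\le n^{3/2-\varepsilon}$, by Stark and Wormald. Each new formula involves four functions that do not depend on $n$ and are given by explicit convergent series.

For $m\ge Cn^{3/2}$ we also describe a typical triangle-free graph up to total variation distance $o(1)$. The edges inside the parts of its max cut form a conditioned exponential random graph involving only subgraphs with at most four edges. Three edges suffice when $m\gg n^{3/2}$, and two suffice when $m\ge\frac{1+\varepsilon}{4\sqrt3}n^{3/2}\sqrt{\log n}$. The same results hold for $G(n,p)$ conditioned to have no triangle.
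\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cT(n,m)$ be the set of labelled triangle-free graphs with $n$ vertices and $m$ edges. How large is this set, and what does a typical member look like? Both answers depend on how $m$ compares with $n^{3/2}$.

Erd\H{o}s, Kleitman and Rothschild~\cite{EKR} showed that a uniformly random triangle-free graph is bipartite with high probability (whp). The density at which this behaviour sets in is known.

\begin{theorem}[Osthus, Pr\"omel and Taraz~\cite{OPT}]\label{thmOPT}
Fix $\varepsilon>0$. A uniformly random member of $\cT(n,m)$ is whp bipartite if $m\ge(1+\varepsilon)\frac{\sqrt3}{4}n^{3/2}\sqrt{\log n}$, and whp not bipartite if $n/2\le m\le(1-\varepsilon)\frac{\sqrt3}{4}n^{3/2}\sqrt{\log n}$.
\end{theorem}

\L uczak~\cite{Luc} proved that a weaker kind of order survives down to a large constant times $n^{3/2}$: the max cut $(A,B)$ contains most of the edges. We call this the \emph{ordered regime}, and the edges inside $A$ and $B$ are the \emph{defect edges}. Counting then amounts to summing over all possible sets of defect edges. This sum has been evaluated in the following range.

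\begin{theorem}[Jenssen, Perkins and Potukuchi~{\cite[Theorems 1.11 and 1.12]{JPP}}]\label{thmJPP}
For $m\ge\frac{13}{56}n^{3/2}\sqrt{\log n}$, an explicit formula gives $|\cT(n,m)|$ up to a factor $1+o(1)$. Up to total variation distance $o(1)$, the defect graphs in $A$ and $B$ are independent exponential random graphs, weighted by their numbers of edges and two-edge paths, and conditioned on triangle-freeness and a degree bound.
\end{theorem}

In the sparse, or \emph{disordered}, regime, asymptotic formulas are known for $m\le n^{3/2-\varepsilon}$, through work of Janson, \L uczak and Ruci\'nski~\cite{JLR}, Wormald~\cite{Wor}, and Stark and Wormald~\cite{SW}; see also Mousset, Noever, Panagiotou and Samotij~\cite{MNPS}. The number of terms in these formulas is unbounded as $\varepsilon\to0$.

Between the two ranges the known formulas are for the logarithm. For $m=\Theta(n^{3/2})$, the quantity $\log|\cT(n,m)|$ and its analogue for $G(n,p)$ have been determined up to an error $o(n^{3/2})$, in work of Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPSlower,JPPSrs} and of Kwan and Pham~\cite{KP}. The latter also show that $G(n,p)$ has a single phase transition, at $p\approx4.341n^{-1/2}$. Efficient randomized algorithms for approximate counting are known when $p\sqrt n$ is small or large~\cite{JPPSsample}.

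We determine $\log|\cT(n,m)|$ up to an error $o(1)$ for all the remaining $m$ outside a window $[cn^{3/2},Cn^{3/2}]$. These are the two extensions proposed in~\cite[Section 1.3]{JPP}.

\subsection{Main results}

For a graph $\Gamma$, write $v(\Gamma)$, $|\Gamma|$ and $\Delta(\Gamma)$ for its number of vertices, number of edges and maximum degree. Let $Z_\Gamma(\lam)=\sum_I\lam^{|I|}$, summed over the independent sets of $\Gamma$, and put
\[
\pi_\Gamma=Z_\Gamma(\lam)(1+\lam)^{-v(\Gamma)}.
\]
We write $S\sq T$ for the Cartesian product, $(a)_j$ for the falling factorial, and $\partial=\lam\frac{d}{d\lam}$.

\subsubsection{The ordered regime}

\begin{defn}\label{defPhi}
Define $c_k(a,b,\lam)$ by the formal identity
\begin{equation}\label{eqck}
\sum_{k\ge1}c_kt^k=\log\sum_{S,T}\frac{(a)_{v(S)}(b)_{v(T)}}{|\Aut S|\,|\Aut T|}\,(t\lam)^{|S|+|T|}\,\pi_{S\sq T}\,\pi_S^{\,b-v(T)}\,\pi_T^{\,a-v(S)},
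\end{equation}
where $S$ and $T$ range over unlabelled triangle-free graphs without isolated vertices, including the null graph. Let $\phi_{k,r}(x,y)$ be the coefficient of $\lam^{r-3}$ in the Laurent series of $c_k(x\lam^{-2},y\lam^{-2},\lam)$ at $\lam=0$, and let
\[
\Phi_r(x,y)=\sum_{k\ge1}\phi_{k,r}(x,y).
\]
\end{defn}

Each $\phi_{k,r}$ is a polynomial in $x,y,\eu^{-x},\eu^{-y}$, obtained by a finite calculation on graphs with at most $k$ edges. The first few are listed in~\eqref{eqTable}. Proposition~\ref{propConv} shows that the series $\Phi_r$ converges geometrically when $x$ and $y$ are large and comparable. With $X=n\lam^2$, set
\begin{align*}
\cF(\lam)&=\frac{n^2}4\log(1+\lam)+\sum_{r=0}^3\lam^{r-3}\,\Phi_r\Big(\frac X2,\frac X2\Big),\\
\beta(\lam)&=\lam\bigg(1-\frac12\,\frac{d^2}{ds^2}\Phi_0\Big(\frac X2+s,\frac X2-s\Big)\Big|_{s=0}\bigg).
\end{align*}

\begin{theorem}\label{thmCount}
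There is $C>0$ such that the following holds for $Cn^{3/2}\le m\le\frac9{20}n^{3/2}\sqrt{\log n}$. The equation $\partial\cF(\lam)=m$ has a unique solution with $|\lam n^2/m-4|\le\frac1{10}$, and for this $\lam$,
\[
|\cT(n,m)|\sim\frac{2^n\,\eu^{\cF(\lam)}}{\lam^m\sqrt{4\pi n\,\beta(\lam)\,\partial^2\cF(\lam)}}\,.
\]
\end{theorem}

Since $\frac9{20}>\frac{\sqrt3}4$, larger $m$ are covered by Theorem~\ref{thmOPT}.

To describe the typical structure, let $J(S)$ denote the number of copies of $J$ in $S$, and put $D=1/(n\lam^3)$.

\begin{defn}
Let $(A,B)$ be a partition of $[n]$. An \emph{exponential random graph of order $d$} is a probability measure on pairs of triangle-free graphs $S\subseteq\binom A2$, $T\subseteq\binom B2$ of maximum degree at most $D$, proportional to
\[
\exp\Big\{\sum_J\big(\theta^A_J\,J(S)+\theta^B_J\,J(T)\big)\Big\}.
\]
Here $J$ ranges over the connected triangle-free graphs with between $1$ and $d$ edges, and the parameters are real. In a \emph{coupled} exponential random graph, the exponent also contains a quadratic polynomial in $|S|$ and $|T|$.
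\end{defn}

Without the coupling, $S$ and $T$ are independent. There are two graphs $J$ for $d=2$, four for $d=3$, and eight for $d=4$.

\begin{theorem}\label{thmStructure}
Let $m$ and $\lam$ be as in Theorem~\ref{thmCount}, and let $G$ be uniform in $\cT(n,m)$. Whp $G$ has a unique max cut $(A,B)$, whose sides we label at random. Up to total variation distance $o(1)$, the cut and the graph are generated as follows.
\begin{enumerate}
\item Choose $\kappa\in\mathbb Z+n/2$ with $|\kappa|\le n^{0.3}$, with probability proportional to $\eu^{-\beta(\lam)\kappa^2}$. Choose $A$ uniformly among sets of size $n/2+\kappa$.
\item Choose the defect edges $(S,T)$ from a coupled exponential random graph of order $4$, whose parameters depend only on $n$, $m$ and $\kappa$.
\item Choose the crossing edges as a uniform independent set of size $m-|S|-|T|$ in $(A,S)\sq(B,T)$.
\end{enumerate}
If $m/n^{3/2}\to\infty$, an uncoupled model of order $3$ can be used in Step \textup{(2)}. If $m\ge\frac{1+\varepsilon}{4\sqrt3}n^{3/2}\sqrt{\log n}$ for fixed $\varepsilon>0$, an uncoupled model of order $2$ can be used.
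\end{theorem}

Thus a model of the kind in Theorem~\ref{thmJPP} stays accurate when the constant $\frac{13}{56}\approx0.232$ is lowered to any constant above $\frac1{4\sqrt3}\approx0.144$. It was expected in~\cite{JPP} that the list of relevant subgraphs would keep growing as the density falls. In fact it stops growing. Our parameters are defined by the triangular linear system~\eqref{eqTheta}, not by closed formulas.

\subsubsection{The disordered regime}

Let $Z(\lam)=\sum_G\lam^{|G|}$, summed over all triangle-free graphs on $[n]$. The Taylor coefficients of $\log Z$ are polynomials in $n$, so that formally
\[
\log Z(\lam)=\sum_{k,i\ge1}\psi_{k,i}\,n^i\lam^k
\]
with rational $\psi_{k,i}$ independent of $n$. We keep four diagonals of this array:
\[
\Psi_r(X)=\sum_{i\,:\,2i+r\ge4}\psi_{2i+r-3,\,i}\,X^i,\qquad \cG(\lam)=\sum_{r=0}^3\lam^{r-3}\,\Psi_r(n\lam^2).
\]

\begin{theorem}\label{thmSparse}
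The series $\Psi_0,\dots,\Psi_3$ have positive radius of convergence, and there is $c>0$ such that the following holds for $n\le m\le cn^{3/2}$. The equation $\partial\cG(\lam)=m$ has a unique solution with $|\lam n^2/m-2|\le\frac1{10}$, and for this $\lam$,
\[
|\cT(n,m)|\sim\frac{\eu^{\cG(\lam)}}{\lam^m\sqrt{2\pi\,\partial^2\cG(\lam)}}\,.
\]
\end{theorem}

\subsection{Methods}

We start from the reduction in~\cite{JPP,JPPSsample} to a sum over cuts and sparse defect graphs. The obstacle identified in~\cite{JPP} is to control cumulants of high order under the defect distribution. We use instead the classical Kirkwood--Salsburg equations~\cite[Chapter 4]{Rue}, which express the probability of containing a graph $F$ through the probabilities of containing other graphs.

In the usual argument these equations define a contraction. Here that fails, because of graphs $F$ with large degrees. However, we only need to iterate about $\log^2n$ times, and so few iterations put almost no weight on graphs with more than $n^{1/5}$ edges. We therefore work with polynomials of bounded degree, where there is a contraction, and bound the truncation error directly. The same contraction holds when the sizes of $A$ and $B$ are replaced by complex numbers. Cauchy's estimates then reorganize the expansion into powers of $\lam$.

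For the structure theorem we prove a Poincar\'e inequality by the Bochner method of Boudou, Caputo, Dai Pra and Posta~\cite{BCDP} and Kondratiev, Kuna and Ohlerich~\cite{KKO}. We iterate it as in the theory of higher-order concentration~\cite{AW,GSS}. The passage to a fixed number of edges through a local limit theorem follows the approach of~\cite{JPSS,JPP}.

\subsection{Outlook}

We have not optimized $c$ or $C$, and we obtain no asymptotic formula between $cn^{3/2}$ and $Cn^{3/2}$. We do not claim that the full Taylor series of $\log Z(\lam)$ converges at these densities. Closed forms for $\Phi_1,\Phi_2,\Phi_3$, like the one for $\Phi_0$ in Remark~\ref{remKP}, would be of interest.

\subsection{A note on asymptotic notation}

Limits are taken as $n\to\infty$, and $n$ is assumed large. Implicit constants are absolute unless stated otherwise. The absolute constant $X_0$ is taken large compared with them. We write $\eu$ for Euler's number, $e$ for an edge, and $F+e$ and $F-e$ for adding and deleting an edge.

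\section{Results for Erd\H{o}s--R\'enyi random graphs}

Put $\lam=p/(1-p)$. The probability that $G(n,p)$ has no triangle is $(1+\lam)^{-\binom n2}Z(\lam)$. Conditioned on this event, its law is $\mu_\lam(G)=\lam^{|G|}/Z(\lam)$.

\subsection{The ordered regime}

\begin{theorem}\label{thmZ}
If $X_0\le n\lam^2\le4\log n$, then
\[
Z(\lam)\sim\frac{2^n\,\eu^{\cF(\lam)}}{\sqrt{2n\beta(\lam)}}\,.
\]
\end{theorem}

\begin{theorem}\label{thmMu}
If $X_0\le n\lam^2\le4\log n$, then the description in Theorem~\ref{thmStructure} holds for $G\sim\mu_\lam$. The parameters now depend on $n,\lam,\kappa$, and in Step \textup{(3)} an independent set $I$ is chosen with probability proportional to $\lam^{|I|}$. An uncoupled model of order $3$ suffices if $n\lam^2\to\infty$, and one of order $2$ suffices if $n\lam^2\ge(\frac13+\varepsilon)\log n$ for fixed $\varepsilon>0$.
\end{theorem}

When $n\lam^2$ has order $\log n$, only finitely many terms matter.

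\begin{cor}\label{corFinite}
Fix $\gamma>0$, suppose $\gamma^2\log n\le n\lam^2\le4\log n$, and let $x=n\lam^2/2$. Then
\[
Z(\lam)\sim\frac{2^n(1+\lam)^{n^2/4}}{\sqrt{2n\lam}}\exp\Big\{\sum_{k\ge1,\ r\ge0\,:\ k\gamma^2+r\le3}\lam^{r-3}\phi_{k,r}(x,x)\Big\}.
\]
\end{cor}

For $\gamma>\sqrt3/2$ the sum involves only the following values at $(x,x)$, which are computed in Appendix~\ref{appCoeff}:
\begin{equation}\label{eqTable}
\begin{aligned}
\phi_{1,0}&=x^2\eu^{-x},&\phi_{2,0}&=2x^4\eu^{-2x},\\
\phi_{1,1}&=2x^3\eu^{-x},&\phi_{2,1}&=\big(\tfrac{17}2x^5-\tfrac{35}4x^4-\tfrac12x^2\big)\eu^{-2x},\\
\phi_{1,2}&=\big(2x^4-\tfrac72x^3-x\big)\eu^{-x},\quad&\phi_{3,0}&=\big(8x^6-\tfrac{16}3x^5-\tfrac13x^3\big)\eu^{-3x}.
\end{aligned}
\end{equation}
Theorem~\ref{thmJPP} corresponds to $\gamma\ge\frac{13}{14}$. Two of these coefficients differ from the formula displayed in~\cite{JPP}; see Remark~\ref{remCompare}.

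\begin{remark}\label{remKP}
Kwan and Pham~\cite[Theorem 1.6]{KP} express the limit of $n^{-3/2}\log Z(\lam)$, for fixed $n\lam^2$, as a two-variable optimization problem. Comparison with Theorem~\ref{thmZ} gives, for all large $x$,
\[
\Phi_0(x,x)=\max_{u,v\in[0,1]}\Big\{x^2(u-u\log u+v-v\log v-1)-x^3\big(u^2v+\tfrac13v^3\big)\Big\}.
\]
Together with~\eqref{eqTable}, this makes Corollary~\ref{corFinite} fully explicit for $\gamma>\sqrt{2/3}$. Our proofs do not use this identity.
\end{remark}

\subsection{The disordered regime}

\begin{theorem}\label{thmZsparse}
There is $c'>0$ such that $\log Z(\lam)=\cG(\lam)+O(\lam)$ for $n^{-1}\le\lam\le c'n^{-1/2}$.
\end{theorem}

\section{Proof roadmap}

Given a partition $(A,B)$ of $[n]$, let $a=|A|$, $b=|B|$, $\kappa=a-n/2$ and $\cE=\binom A2\cup\binom B2$. A graph $F\subseteq\cE$ has parts $S\subseteq\binom A2$ and $T\subseteq\binom B2$, and we write $F_\square=(A,S)\sq(B,T)$. If $F$ is triangle-free, then a set of crossing edges creates no triangle with $F$ exactly when it is independent in $F_\square$. Let $\cD(D')$ be the set of triangle-free $F\subseteq\cE$ with $\Delta(F)\le D'$. The total weight of the triangle-free graphs whose defect graph lies in $\cD(D')$ is
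\[
Z_{A,B}(\lam;D')=\sum_{F\in\cD(D')}\lam^{|F|}Z_{F_\square}(\lam).
\]
The following is the only result about triangle-free graphs that our proofs assume.

\begin{theorem}[{\cite[Theorem 2.9 and Lemma 5.1]{JPP}, \cite[Proposition 4.3]{JPPSsample}}]\label{thmInput}
Let $\alpha=1/(96\eu^3)$ and $X_0\le n\lam^2\le4\log n$. Summing over ordered partitions,
\[
Z(\lam)=\big(1+O(\eu^{-\sqrt n})\big)\cdot\frac12\sum_{(A,B):\,|\kappa|\le n/20}Z_{A,B}(\lam;\alpha/\lam).
\]
Choose $(A,B)$ with probability proportional to its summand, and then a graph $G$ counted by that summand with probability proportional to $\lam^{|G|}$. The law of $G$ is within total variation distance $O(\eu^{-\sqrt n})$ of $\mu_\lam$. With probability at least $1-\eu^{-\lam n/25}$, the partition is the unique max cut of $G$.
\end{theorem}

Section~\ref{secTools} collects tools, and Section~\ref{secKS} develops the expansion. We apply it to $Z_{A,B}$ in Section~\ref{secOrdered} and to $Z$ itself in Section~\ref{secDisordered}. Section~\ref{secDefect} treats the defect distribution, and Section~\ref{secFixed} fixes the number of edges.

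\subsection{Notation}

Throughout, $X=n\lam^2$, $D=1/(X\lam)$ and $q=\lam\eu^{-X/2}$, except that $X$ and $D$ serve as free parameters where indicated. Let $I_e$ be the indicator that $e$ is present, and let $I_W=\prod_{e\in W}I_e$. For a function $g$ on subsets of $\cE$, put $\nabla_eg(F)=g(F\cup\{e\})-g(F\setminus\{e\})$ and $\nabla_W=\prod_{e\in W}\nabla_e$. Note that $\nabla_e\nabla_e=0$. For an edge set $W$, we write $v(W)$ for the number of vertices that it covers.

\section{Tools and preliminaries}\label{secTools}

Suppose nonnegative weights satisfy $w(F+e)\le\bar q\,w(F)$ whenever $e\notin F$. Under the measure proportional to $w$,
\begin{equation}\label{eqDom}
\E I_W\le\bar q^{|W|},\qquad\Prob(\Delta>D')\le n(\eu n\bar q/D')^{D'}\quad\text{if }D'\ge\eu n\bar q.
\end{equation}
The first bound follows by deleting the edges of $W$, and the second by a union bound over stars.

\subsection{Cluster expansion and the hard-core model}

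For a tuple $\mathbf v=(v_1,\dots,v_\ell)$ of vertices of $\Gamma$, let $y_{ij}=1$ if $v_i$ and $v_j$ are equal or adjacent, and $y_{ij}=0$ otherwise.

\begin{lemma}[Penrose~\cite{Pen}; see also~\cite{SS}]\label{lemPenrose}
To each tree $\tau$ on $[\ell]$ one can assign a set $R(\tau)$ of pairs outside $\tau$ so that, for every graph $\Gamma$, the coefficient of $\lam^\ell$ in $\log Z_\Gamma(\lam)$ is $\frac1{\ell!}\sum_{\mathbf v}\varphi(\mathbf v)$, where
\[
\varphi(\mathbf v)=(-1)^{\ell-1}\sum_\tau\prod_{ij\in\tau}y_{ij}\prod_{ij\in R(\tau)}(1-y_{ij}).
\]
\end{lemma}

There are $\ell^{\ell-2}$ trees, and $\ell^\ell/\ell!\le\eu^\ell$. So if $\Delta(\Gamma)+1\le\delta$, the coefficient is at most $v(\Gamma)\eu^\ell\delta^{\ell-1}$ in absolute value, and the series converges for $|\lam|\delta<1/\eu$.

\begin{lemma}\label{lemLLT}
Let $\Gamma$ have $N$ vertices, and let $\lam(\Delta(\Gamma)+1)$ be smaller than a suitable absolute constant. Let $Y$ be the size of an independent set $I$ chosen with probability proportional to $\lam^{|I|}$. Then $\Var Y=\Theta(\lam N)$ and $|\E\,\eu^{i\vartheta Y}|\le\eu^{-\lam N\vartheta^2/10}$ for $|\vartheta|\le\pi$. If $\lam N\to\infty$, then uniformly in $j$ and $\Gamma$,
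\[
\Prob(Y=j)=\frac{\eu^{-(j-\E Y)^2/(2\Var Y)}+o(1)}{\sqrt{2\pi\Var Y}}\,.
\]
\end{lemma}

\begin{proof}
Write $\log Z_\Gamma=\sum_\ell z_\ell\lam^\ell$, where $z_1=N$. The coefficient bound gives $\sum_{\ell\ge2}\ell^3|z_\ell|\lam^\ell\le\lam N/2$. Also $\log\E\,\eu^{i\vartheta Y}=\sum_\ell z_\ell\lam^\ell(\eu^{i\ell\vartheta}-1)$. Since $1-\cos\ell\vartheta\le\ell^2(1-\cos\vartheta)$, the real part of this is at most $-\frac12\lam N(1-\cos\vartheta)\le-\lam N\vartheta^2/10$. The series also equals $i\vartheta\E Y-\frac12\vartheta^2\Var Y+O(\lam N|\vartheta|^3)$, with $\Var Y=\sum_\ell\ell^2z_\ell\lam^\ell$. Fourier inversion completes the proof.
\end{proof}

\subsection{A Poincar\'e inequality}

The next proof uses the Bochner identity of~\cite{BCDP,KKO}. The point specific to our setting is that a hard degree bound contributes a positive semidefinite term, and so costs nothing.

\begin{lemma}\label{lemPoincare}
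Let $U$ be a real function on subsets of $\cE$, and let $\nu\propto\eu^U$ on $\cD(D)$. Suppose that for all $F\in\cD(D)$ and $e\in\cE$,
\[
\nabla_eU(F)\le\log\bar q,\qquad\max_f|\nabla_e\nabla_fU(F)|\le1,\qquad\sum_f|\nabla_e\nabla_fU(F)|\le M,
\]
where $\bar q(1+2D+2M)\le\frac12$. Put $r_e(F)=\nu(F+e)/\nu(F)$ for $e\notin F$, and $r_e(F)=0$ for $e\in F$. Then for every real function $g$,
\[
\Var g\le2\,\E\sum_er_e(\nabla_eg)^2\le2\bar q\sum_e\E(\nabla_eg)^2.
\]
\end{lemma}

\begin{proof}
The generator $\cL g(F)=\sum_fr_f(F)\nabla_fg(F)-\sum_{f\in F}\nabla_fg(F)$ is reversible and irreducible. Its Dirichlet form is $\mathsf E(g,h)=\E\sum_er_e\nabla_eg\,\nabla_eh$. It suffices to show that $\mathsf E(g,-\cL g)\ge\frac12\mathsf E(g,g)$, since applying this to eigenfunctions gives spectral gap at least $\frac12$.

When $r_e(F)>0$ we have, with all differences on the right evaluated at $F$,
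\[
-\nabla_e\cL g(F)=\nabla_eg+\sum_{f\in F}\nabla_e\nabla_fg-\sum_fr_f(F+e)\nabla_e\nabla_fg+\sum_f\big(r_f(F)-r_f(F+e)\big)\nabla_fg.
\]
Multiply by $r_e\nabla_eg$, sum over $e$, and take expectations. In the second term substitute $F+f$ for $F$, and use $r_f(F)r_e(F+f)=r_e(F)r_f(F+e)$. The second and third terms then add up to $\E\sum_{e,f}r_e(F)r_f(F+e)(\nabla_e\nabla_fg)^2\ge0$. Hence
\[
\mathsf E(g,-\cL g)\ge\mathsf E(g,g)+\E\sum_{e,f}\Lambda_{ef}\,(r_e\nabla_eg)(r_f\nabla_fg),
\]
where $\Lambda_{ef}=1-r_f(F+e)/r_f(F)$ is a symmetric matrix indexed by the pairs with $r_e(F)>0$.

Let $\Pi_{ef}$ count the vertices in $e\cap f$ of degree $\lfloor D\rfloor-1$ in $F$. This is a Gram matrix, so it is positive semidefinite. On the diagonal, $|\Lambda_{ee}-\Pi_{ee}|\le1$. For $e\ne f$ there are three cases.
\begin{itemize}
\item If $\Pi_{ef}=1$, then $\Lambda_{ef}=1$.
\item If $e$ and $f$ form a triangle with an edge of $F$, then $\Lambda_{ef}=1$. For each $e$ there are at most $2D$ such $f$.
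\item Otherwise $\Pi_{ef}=0$ and $|\Lambda_{ef}|=|1-\eu^{\nabla_e\nabla_fU}|\le2|\nabla_e\nabla_fU|$.
\end{itemize}
So each row of $\Lambda-\Pi$ has absolute sum at most $1+2D+2M$. As $r_e\le\bar q$, the last expectation is at least $-\frac12\mathsf E(g,g)$.
\end{proof}

\section{A truncated Kirkwood--Salsburg expansion}\label{secKS}

In this section $A$ and $B$ are disjoint sets of size at most $N$, and $B$ may be empty. Fix an integer $L\ge1$ and a number $\xi>0$ with
\begin{equation}\label{eqXi}
\xi L\le1,\qquad N\xi^2\le1.
\end{equation}

\subsection{Two norms}

Let $\cP$ be the algebra of complex functions on $\{F\subseteq\cE:|F|\le L\}$. Each $f\in\cP$ is uniquely a polynomial $\sum_{|W|\le L}\hat f(W)I_W$. Products are computed by using $I_e^2=I_e$ and discarding monomials of degree greater than $L$. Define
\[
\|f\|=\sum_W|\hat f(W)|\,\xi^{|W|},\qquad\|f\|_*=\max_{|F|\le L}\xi^{-|F|}\,\|fI_F\|.
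\]
The first norm is not submultiplicative. The second is the operator norm of multiplication by $f$. Thus $\|fg\|\le\|f\|_*\|g\|$ and $\|\eu^f\|_*\le\eu^{\|f\|_*}$.

For $e=uu'$, let
\[
\chi_e(s)=\prod_{u^*}(1-sI_{uu^*}I_{u'u^*}),
\]
where $u^*$ ranges over the other vertices on the same side as $e$. So $\chi_e(1)$ indicates that $e$ closes no triangle. Suppose $|F|\le L$ and $e$ closes no triangle with $F$. For $|s|\le2$, the coefficients of $I_F\chi_e(s)$ are dominated by those of $I_F\chi_e(-2)$. The factors of $\chi_e$ involve disjoint sets of variables, and $F$ contains at most one variable from each. Hence, even without discarding any monomials,
\begin{equation}\label{eqChi}
\|I_F\chi_e(-2)\|\le\xi^{|F|}(1+2\xi)^L(1+2\xi^2)^N\le\eu^4\xi^{|F|}.
\end{equation}

\subsection{Bounding the coefficients}

Consider complex weights with $w(\emptyset)=1$ and
\begin{equation}\label{eqRatio}
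w(F+e)=z_e\,\chi_e(1;F)\,\eu^{h_e(F)}\,w(F)\qquad(e\notin F,\ |F|<L).
\end{equation}
Assume that $|z_e|\le z$ and $\|h_e\|_*\le M$ for all $e$, and put
\[
\rho=2\eu^{M+4}z/\xi.
\]
For each nonempty $F$ choose an edge $e=e(F)\in F$. Define a linear map $K$ on $\cP$ by $K1=0$ and
\[
KI_F=z_e\,I_{F-e}\,(1-I_e)\,\chi_e(1)\,\eu^{h_e}.
\]
If $e$ closes a triangle with $F-e$, then $KI_F=0$. Otherwise~\eqref{eqChi} applies. Hence $\|Kf\|\le\rho\|f\|$ for all $f\in\cP$.

\begin{prop}\label{propCoeff}
Let $\Xi(\mathbf t)=\sum_{|F|\le L}w(F)\prod_{e\in F}t_e$, and let $1\le k\le L$. The absolute values of the degree $k$ coefficients of $\log\Xi(\mathbf t)$ sum to at most $N^2\xi\rho^k$. When all $t_e$ equal $t$, the coefficient of $t^k$ in $\log\Xi$ is $\frac1k\sum_e(K^kI_e)(\emptyset)$.
\end{prop}

\begin{proof}
Work with formal power series modulo terms of degree greater than $L$. Put $\langle f\rangle=\Xi^{-1}\sum_Ff(F)w(F)\prod_{e\in F}t_e$. By~\eqref{eqRatio}, $\langle I_F\rangle=t_{e(F)}\langle KI_F\rangle$ for $F\neq\emptyset$. Define $K_{\mathbf t}1=0$ and $K_{\mathbf t}I_F=t_{e(F)}KI_F$. Then $\langle f\rangle=f(\emptyset)+\langle K_{\mathbf t}f\rangle$.

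Iterating, the degree $k$ part of $\langle I_e\rangle$ is $(K_{\mathbf t}^kI_e)(\emptyset)$. Expanding the matrix power shows that its coefficients have absolute sum at most $\rho^k\|I_e\|=\rho^k\xi$. Finally, the degree $k$ part of $\sum_e\langle I_e\rangle$ is $k$ times that of $\log\Xi$.
\end{proof}

The bound on absolute values lets us pass to a complex number of vertices.

\begin{cor}\label{corComplex}
Suppose also that $w(F)=w(S,T)$ depends only on the isomorphism types of $S$ and $T$ with isolated vertices removed. Let $k\le L$, and let $a',b'\in\mathbb C$ satisfy $|a'|\le|A|-2k$ and either $|b'|\le|B|-2k$ or $b'=0$. Then the coefficient of $t^k$ in
\[
\log\sum_{S,T}\frac{(a')_{v(S)}(b')_{v(T)}}{|\Aut S|\,|\Aut T|}\,t^{|S|+|T|}\,w(S,T)
\]
has absolute value at most $N^2\xi\rho^k$.
\end{cor}

\begin{proof}
The coefficient of a monomial in $\log\Xi(\mathbf t)$ depends only on the weights of subsets of its support. Let $u_{ij}$ be the sum of the coefficients of the degree $k$ monomials whose support covers exactly a given $i$-subset of $A$ and a given $j$-subset of $B$. The coefficient in the statement equals $\sum_{i,j\le2k}\binom{a'}i\binom{b'}ju_{ij}$. Indeed, this holds at nonnegative integers, and both sides are polynomials. For $i,j\le2k$ we have $|\binom{a'}i|\le\binom{|A|}i$ and $|\binom{b'}j|\le\binom{|B|}j$. Now apply Proposition~\ref{propCoeff}.
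\end{proof}

\subsection{Bounding the remainder}

\begin{prop}\label{propRemainder}
Let $N=n$, $L=\lfloor n^{1/5}\rfloor$, $n^{-2/3}\le\xi\le n^{-1/2}$ and $D=n\xi$. Let $w\ge0$ be supported on $\cD(D)$, with $w(\emptyset)=1$. Suppose that the identity in~\eqref{eqRatio} holds whenever $e\notin F$ and $\Delta(F+e)\le D$, with $0<z_e\le z$ and $h_e=\sum_{\ell\ge1}h_{e,\ell}$. Here each $h_{e,\ell}$ is a real polynomial of degree at most $\ell^2$, and
\[
\sum_\ell2^\ell\|h_{e,\ell}\|_*\le M,\qquad\sum_\ell2^\ell|h_{e,\ell}(F)|\le M\quad\text{for all }F\in\cD(D).
\]
Let $\Xi(t)=\sum_Fw(F)t^{|F|}$ and $k_0=\lceil\log^2n\rceil$. If $\rho\le\frac12$, then
\[
\log\Xi(1)=\sum_{k=1}^{k_0}[t^k]\log\Xi(t)+O(n^22^{-k_0}).
\]
\end{prop}

\begin{proof}
For $0<t\le1$, let $\E_t$ denote expectation under the measure proportional to $w(F)t^{|F|}$. For $f\in\cP$, the expression $\E_tf$ refers to the polynomial of degree at most $L$ that represents $f$. Since $\rho\le\frac12$, we have $z\eu^M\le\xi/100$. So by~\eqref{eqDom},
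\begin{equation}\label{eqRuelle}
\E_tI_W\le(t\xi/100)^{|W|}\quad\text{for all }W,
\end{equation}
and in particular $|\E_tf|\le\|f\|$. Let $j_0=\lfloor n^{1/20}\rfloor$. We claim that
\begin{equation}\label{eqApproxKS}
|\E_tI_F-t\,\E_tKI_F|=O\big(t\,2^{-j_0}\xi^{|F|}\big)\qquad(1\le|F|\le L).
\end{equation}

If $|F|>L/2$, every monomial of $KI_F$ has degree at least $|F|-1$. By~\eqref{eqRuelle}, both terms are then $O(t2^{-L/2}\xi^{|F|})$. If $e=e(F)$ closes a triangle with $F-e$, both terms vanish. In the remaining case define
\[
g(s)=z_e\,I_{F-e}\,(1-I_e)\,\chi_e(s)\exp\Big\{\sum_\ell s^\ell h_{e,\ell}\Big\}=\sum_{j\ge0}g_js^j\qquad(|s|\le2).
\]
The polynomial $g_j$ has degree at most $|F|+2j^2$. Hence $g^\circ=\sum_{j\le j_0}g_j$ has degree at most $L$. We make three comparisons.

First, $\E_tI_F=t\,\E_t[g(1)\mathbf 1\{\Delta(G+e)\le D\}]$, where $G$ is the random graph. If the indicator vanishes, then some endpoint of $e$ meets at least $j=\lceil D/2\rceil$ edges of $G\setminus F$. By~\eqref{eqRuelle}, dropping the indicator changes the expectation by at most
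\[
z\eu^M\xi^{|F|-1}\cdot2\binom nj(\xi/100)^j=O(2^{-D}\xi^{|F|}).
\]

Second, on $\cD(D)$ we have $|g(s)|\le z\eu^MI_{F-e}\chi_e(-2)$ for $|s|\le2$. Cauchy's estimate gives $|g(1)-g^\circ|\le2^{-j_0}z\eu^MI_{F-e}\chi_e(-2)$ pointwise. By~\eqref{eqChi} and~\eqref{eqRuelle}, the expectation of this bound is $O(2^{-j_0}\xi^{|F|})$.

Third, view $g$ as a $\cP$-valued analytic function. Then $g(1)=KI_F$, and $\|g(s)\|\le\rho\xi^{|F|}$ for $|s|\le2$. Cauchy's estimate gives $\|KI_F-g^\circ\|\le2^{-j_0}\xi^{|F|}$, which bounds $|\E_tKI_F-\E_tg^\circ|$. This proves~\eqref{eqApproxKS}.

By linearity, $\E_tf=f(\emptyset)+t\,\E_tKf+O(t2^{-j_0}\|f\|)$ for every $f\in\cP$. Apply this to $I_e,KI_e,\dots,K^{k_0}I_e$ in turn. Since $\|K^kI_e\|\le2^{-k}$ and $j_0\ge k_0$,
\[
\E_tI_e=\sum_{k=1}^{k_0}t^k(K^kI_e)(\emptyset)+O(t2^{-k_0}).
\]
Now $\sum_e\E_tI_e=t\frac d{dt}\log\Xi(t)$. Sum over $e$, divide by $t$, and integrate over $(0,1]$. Proposition~\ref{propCoeff}, which applies because $L\le D$, identifies the resulting terms.
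\end{proof}

\section{The ordered regime}\label{secOrdered}

\subsection{The effect of one defect edge}

Let $A$ and $B$ be disjoint sets of size at most $N$. Write
\[
H(F)=\log\pi_{F_\square}=\sum_{\ell\ge2}H_\ell(F)\lam^\ell .
\]
Apply Lemma~\ref{lemPenrose} to $F_\square$. Each $y_{ij}$ is $0$, $1$, or a single variable $I_f$. In the last case $v_i$ and $v_j$ agree in one coordinate, and $f$ is the pair formed by their other coordinates; we say that $ij$ \emph{uses} $f$. So $H_\ell$ is a polynomial of degree at most $\binom\ell2$. Also $H_2=-|B||S|-|A||T|$. For $e\subseteq A$ we therefore have
\[
\nabla_eH=-|B|\lam^2+h_e,\qquad h_e=\sum_{\ell\ge3}\lam^\ell\,\nabla_eH_\ell .
\]
Here and below, the case $e\subseteq B$ is symmetric. Pointwise estimates like part (a) of the next lemma appear in~\cite{JPP,JPPSsample}.

\begin{lemma}\label{lemLocal}
Let $e\subseteq A$ and $\ell\ge3$.
\begin{enumerate}
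\item[(a)] $|\nabla_eH_\ell(F)|\le2\eu^\ell|B|\,(2\Delta(F)+2)^{\ell-2}$.
\item[(b)] If $\xi L^2\le1$, then $\|\nabla_eH_\ell\|_*=O\big(\eu^\ell N(L+2+2N\xi)^{\ell-2}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=uu'$. A tuple contributes only if it has entries $v_i=(u,u^*)$ and $v_j=(u',u^*)$ for some $i,j,u^*$. Fix $i$, $j$, a tree $\tau$, and the value of $I_e$. There are at most $2\ell^\ell\le2\eu^\ell\ell!$ such choices. Root $\tau$ at $i$, and reveal the entries with parents before children. There are $|B|$ choices for $u^*$, and these determine $v_i$ and $v_j$.

For (a), each of the other $\ell-2$ entries is equal or adjacent to its parent in $(F+e)_\square$. This leaves at most $2\Delta(F)+2$ choices for it.

For (b), fix $F$ with $|F|\le L$. The term of $\varphi(\mathbf v)$ belonging to $\tau$ is either zero or $\pm I_P\prod_{f\in P'}(1-I_f)$. Here $P$ is the set of pairs other than $e$ used by $\tau$, and $P'$ is a set of pairs of coordinates of $\mathbf v$. Its product with $I_F$ vanishes in $\cP$ unless $|F\cup P|\le L$. In that case $\mathbf v$ has at most $2L+4$ distinct coordinates, so the product has norm at most
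\[
\xi^{|F\cup P|}(1+\xi)^{(2L+4)^2}=O\big(\xi^{|F|}\,\xi^{|P\setminus F|}\big).
\]
It remains to sum $\xi^{|P\setminus F|}$ over such tuples. When an entry other than $v_i,v_j$ is revealed, it may equal its parent. It may use $e$, a pair of $F$, or a pair used earlier, which gives at most $L+1$ choices. Or it may use a new pair, which gives at most $2N$ choices, each of weight $\xi$. So the sum is at most $N(L+2+2N\xi)^{\ell-2}$.
\end{proof}

Suppose that $\lam\in\mathbb C$ and that
\begin{equation}\label{eqParams}
X\ge X_0,\qquad N|\lam|^2\le2X,\qquad XL^2|\lam|\le1,\qquad\xi=|\lam|/X^2.
\end{equation}
Then~\eqref{eqXi} holds, $\xi L^2\le1$, and $|\lam|(L+2+2N\xi)\le7/X$. Summing a geometric series gives
\begin{equation}\label{eqNormh}
\sum_{\ell\ge3}|2\lam|^\ell\,\|\nabla_eH_\ell\|_*=O(1).
\end{equation}

\subsection{Convergence of the series}

For $X\ge X_0$, let $\Omega_X$ be the set of $(x,y)\in\mathbb C^2$ with $|x|,|y|\le X$ and $\re x,\re y\ge X/3$.

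\begin{prop}\label{propConv}
There is an absolute constant $C_1$ with the following property. Let $(x,y)\in\Omega_X$ and $\rho=C_1X^2\eu^{-\min(\re x,\re y)}$. The function $\lam^3c_k(x\lam^{-2},y\lam^{-2},\lam)$ extends holomorphically to $|\lam|\le1/(Xk^2)$, where it is bounded by $4\rho^k$. Consequently
\begin{equation}\label{eqPhiBound}
|\phi_{k,r}(x,y)|\le4\rho^k(Xk^2)^r .
\end{equation}
For each fixed $r$, the series $\Phi_r$ converges uniformly on $\Omega_X$, and $\Phi_r=O_r(X^{r+2}\eu^{-X/3})$ there.
\end{prop}

\begin{proof}
Let $0<|\lam|\le1/(Xk^2)$, $a'=x\lam^{-2}$ and $b'=y\lam^{-2}$. Take auxiliary sets with $|A|=|B|=N=\lceil X|\lam|^{-2}\rceil+2k$. Take $L=k$ and $\xi=|\lam|/X^2$. Then~\eqref{eqParams} holds. For triangle-free $F=(S,T)$ with $|F|\le k$, put
\[
w(F)=\lam^{|F|}\exp\Big\{H(S,T)+\frac{b'-N}N\,H(S,\emptyset)+\frac{a'-N}N\,H(\emptyset,T)\Big\},
\]
and let $w(F)=0$ if $F$ contains a triangle.

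Remove the isolated vertices from $S$ and $T$. Then $F_\square$ is the disjoint union of $S\sq T$, of $N-v(T)$ copies of $S$, of $N-v(S)$ copies of $T$, and of isolated vertices. It follows that
\begin{equation}\label{eqWeight}
w(F)=\lam^{|S|+|T|}\,\pi_{S\sq T}\,\pi_S^{\,b'-v(T)}\,\pi_T^{\,a'-v(S)}.
\end{equation}
For $e\subseteq A$, the identity~\eqref{eqRatio} holds with $z_e=\lam\eu^{-y}$ and with $h_e(S,T)+\frac{b'-N}Nh_e(S,\emptyset)$ in the exponent. Setting the variables inside $B$ to zero does not increase $\|\cdot\|_*$, and $|b'-N|\le2N$. So~\eqref{eqNormh} allows $M=O(1)$. Corollary~\ref{corComplex} now gives
\[
|c_k(a',b',\lam)|\le N^2\xi\rho^k\le4|\lam|^{-3}\rho^k .
\]

The function in the statement is holomorphic on the punctured disc, since the series for every $\log\pi_\Gamma$ involved converges there. It is bounded, so the singularity is removable. Cauchy's estimate gives~\eqref{eqPhiBound}. The last assertion follows because $\rho\le C_1X^2\eu^{-X/3}\le\frac12$.
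\end{proof}

\subsection{A single partition}

From now on $X=n\lam^2$ lies in $[X_0,4\log n]$, and $D=1/(X\lam)$.

\begin{prop}\label{propOneCut}
Let $|\kappa|\le n/20$ and $D/2\le D'\le\alpha/\lam$. Then
\begin{equation}\label{eqCutoff}
Z_{A,B}(\lam;D')=\big(1+O(\eu^{-n^{1/3}})\big)\,Z_{A,B}(\lam;\alpha/\lam),
\end{equation}
and
\[
\log Z_{A,B}(\lam;D')=ab\log(1+\lam)+\sum_{r=0}^3\lam^{r-3}\Phi_r(a\lam^2,b\lam^2)+O(\lam).
\]
\end{prop}

\begin{proof}
If $\Delta(F)\le\alpha/\lam$ and $e\subseteq A$, then $\lam(2\Delta(F)+2)\le3\alpha$, and Lemma~\ref{lemLocal}(a) gives $|h_e(F)|\le b\lam^2/10$. So adding a defect edge multiplies $\lam^{|F|}Z_{F_\square}$ by at most $\lam\eu^{-X/3}$. By~\eqref{eqDom}, the graphs with $\Delta(F)>D/2$ carry a fraction at most $n(2\eu X^2\eu^{-X/3})^{D/2}\le\eu^{-n^{1/3}}$ of the weight. This proves~\eqref{eqCutoff}, and we may take $D'=D$.

Apply Proposition~\ref{propRemainder} to $w(F)=\lam^{|F|}\pi_{F_\square}$ on $\cD(D)$, with $\xi=\lam/X^2$ and $h_{e,\ell}=\lam^\ell\nabla_eH_\ell$. Note that $n\xi=D$. The norm hypothesis is~\eqref{eqNormh}. The pointwise hypothesis follows from Lemma~\ref{lemLocal}(a), since $\lam(2D+2)\le4/X$. Also $z\le\lam\eu^{-X/3}$, so $\rho\le\frac12$.

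As in~\eqref{eqWeight}, and because $k_0\le D$, the first $k_0$ Taylor coefficients of $\log\Xi(t)$ are the $c_k(a,b,\lam)$. Hence
\[
\log Z_{A,B}(\lam;D)=ab\log(1+\lam)+\sum_{k\le k_0}c_k(a,b,\lam)+O(n^22^{-k_0}).
\]
We have $(a\lam^2,b\lam^2)\in\Omega_X$, and $\lam Xk^2\le\frac12$ for $k\le k_0$. By Proposition~\ref{propConv}, replacing $c_k$ by $\sum_{r\le3}\lam^{r-3}\phi_{k,r}$ costs at most $8\lam X^4k^8\rho^k$. These errors sum to $O(\lam X^6\eu^{-X/3})=O(\lam)$. By~\eqref{eqPhiBound}, the terms $\lam^{r-3}\phi_{k,r}$ with $k>k_0$ and $r\le3$ also sum to $O(\lam)$.
\end{proof}

\subsection{Summing over partitions}

\begin{proof}[Proof of Theorem~\ref{thmZ}]
Let $f_r(s)=\Phi_r(X/2+s,X/2-s)$ for $r\le3$. This function is even. It is holomorphic and $O(X^{r+2}\eu^{-X/3})$ on $|s|\le X/6$. So for $|s|\le X/20$,
\[
f_r(s)-f_r(0)=O(X^r\eu^{-X/3}s^2),\qquad f_0(s)-f_0(0)=\tfrac12f_0''(0)s^2+O(s^4).
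\]
In particular $\beta=\lam(1+O(\eu^{-X/3}))$. Take $s=\kappa\lam^2$ and use $ab=n^2/4-\kappa^2$ in Proposition~\ref{propOneCut}. Uniformly for $D/2\le D'\le\alpha/\lam$, we obtain
\begin{align}
\log Z_{A,B}(\lam;D')&=\cF(\lam)-\beta(\lam)\kappa^2+o(1)&&\text{if }|\kappa|\le n^{0.3},\label{eqGauss}\\
\log Z_{A,B}(\lam;D')&\le\cF(\lam)-\lam\kappa^2/2+o(1)&&\text{if }|\kappa|\le n/20.\notag
\end{align}
Hence the partitions with $|\kappa|>n^{0.3}$ carry a fraction $O(\eu^{-n^{0.09}})$ of the sum in Theorem~\ref{thmInput}. For the others, $\binom n{n/2+\kappa}\sim2^n\sqrt{2/(\pi n)}$. Since $\sum_{|\kappa|\le n^{0.3}}\eu^{-\beta\kappa^2}\sim\sqrt{\pi/\beta}$, we conclude that
\[
Z(\lam)\sim\frac12\cdot2^n\sqrt{\frac2{\pi n}}\,\sqrt{\frac\pi\beta}\;\eu^{\cF(\lam)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corFinite}]
Here $\beta\sim\lam$, and at the point $(x,x)$ we have $\rho\le n^{-\gamma^2/2+o(1)}$. By~\eqref{eqPhiBound}, for fixed $k_1$ and $r$,
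\[
\lam^{r-3}\sum_{k\ge k_1}|\phi_{k,r}(x,x)|\le n^{(3-r-k_1\gamma^2)/2+o(1)}.
\]
This is $o(1)$ when $k_1\gamma^2+r>3$.
\end{proof}

\section{The disordered regime}\label{secDisordered}

\begin{proof}[Proof of Theorem~\ref{thmZsparse}]
We use Section~\ref{secKS} with $B=\emptyset$, $z_e=\lam$ and $h_e=0$. Let $d_k(n,\lam)=\lam^k\sum_i\psi_{k,i}n^i$, and fix a small constant $c_0>0$.

First let $X$ and $\lam$ be complex, with $|X|\le c_0$ and $0<|\lam|\le c_0/k$. Take $|A|=N=\lceil c_0|\lam|^{-2}\rceil+2k$, $L=k$ and $\xi=N^{-1/2}$. Then~\eqref{eqXi} holds and $N|\lam|^2\le2c_0$. So $\rho=2\eu^4|\lam|\sqrt N\le\frac12$. Corollary~\ref{corComplex} gives
\[
\Big|\sum_i\psi_{k,i}X^i\lam^{k+3-2i}\Big|=|\lam^3d_k(X\lam^{-2},\lam)|\le(N|\lam|^2)^{3/2}2^{-k}\le2^{-k}.
\]
Therefore $\psi_{k,i}=0$ when $2i>k+3$. With $r=k+3-2i\ge0$, Cauchy's estimate gives
\begin{equation}\label{eqPsiBound}
|\psi_{k,i}|\,c_0^i\le2^{-k}(k/c_0)^r .
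\end{equation}
So each $\Psi_r$ converges absolutely for $|X|\le c_0$.

Now let $n^{-1}\le\lam\le c'n^{-1/2}$ with $c'$ small. By~\eqref{eqDom},
\begin{equation}\label{eqSparseDeg}
\mu_\lam\big(\Delta(G)>\sqrt n\big)\le n\eu^{-\sqrt n}.
\end{equation}
Proposition~\ref{propRemainder}, with $A=[n]$ and $\xi=n^{-1/2}$, then gives $\log Z(\lam)=\sum_{k\le k_0}d_k(n,\lam)+O(\lam)$. By~\eqref{eqPsiBound}, the terms with $k\le k_0$ and $r\ge4$ sum to $O(\lam\sum_k2^{-k}k^4)=O(\lam)$. The terms with $k>k_0$ and $r\le3$ also sum to $O(\lam)$.
\end{proof}

\section{The defect distribution}\label{secDefect}

Let $X_0\le X\le4\log n$, and fix a partition with $|\kappa|\le n^{0.3}$. Write $\cD=\cD(D)$ and $U(F)=|F|\log\lam+H(F)$. Let $\nu\propto\eu^U$ on $\cD$. Unmarked expectations in this section are taken under $\nu$.

Let $\mu_{A,B}$ be the law of the graph obtained by choosing $F\sim\nu$ and then an independent set $I$ of $F_\square$, with probability proportional to $\lam^{|I|}$. By Theorem~\ref{thmInput}, \eqref{eqCutoff} and the proof of Theorem~\ref{thmZ}, we have the following.

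\begin{cor}\label{corMixture}
Up to total variation distance $O(\eu^{-n^{0.09}})$, a sample from $\mu_\lam$ together with its max cut is generated as follows. Choose $(A,B)$ with $|\kappa|\le n^{0.3}$, with probability proportional to $Z_{A,B}(\lam;D)$, and then sample from $\mu_{A,B}$. The law of this partition is within $o(1)$ of the law in Step \textup{(1)} of Theorem~\ref{thmStructure}.
\end{cor}

It remains to approximate $\nu$.

\subsection{Higher differences}

\begin{lemma}\label{lemHigher}
Let $F\in\cD$, and let $W\subseteq\cE$ have $1\le|W|\le5$ and $v=v(W)$.
\begin{enumerate}
\item[(a)] $\nabla_WH(F)=O(n\lam^v)$. This remains true if $H$ is evaluated at any complex $\lam'$ with $|\lam'|\le2\lam$.
\item[(b)] Suppose $W$ is the vertex-disjoint union of nonempty sets $W_1$ and $W_2$. Then
\[
\sum_{W_2'}|\nabla_{W_1\cup W_2'}H(F)|=O\big(n^{v(W_2)}\lam^{v-1}\big),
\]
where $W_2'$ ranges over the copies of $W_2$ in $\cE$ that are vertex-disjoint from $W_1$.
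\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nabla_W\varphi(\mathbf v)=0$ unless every vertex of $W$ is a coordinate of some entry of $\mathbf v$. In any case, $|\nabla_W\varphi(\mathbf v)|$ is at most $2^5$ times the number of trees $\tau$ whose edges all join entries that are equal or adjacent in $(F\cup W)_\square$.

Fix $\tau$. Root it at an entry containing a fixed vertex of $W$, taken from $W_1$ in part (b), and reveal the entries with parents before children. Specify in advance where each vertex of $W$ first appears. Together with the root, this can be done in $O(\ell^{v+1})$ ways. Each step introduces at most one new coordinate. A step that introduces no vertex of $W$ has at most $\delta=2D+11$ choices, and $\lam\delta=O(1/X)$.

For (a), a step that introduces a vertex of $W$ is determined. If the second coordinate of the root lies outside $W$, then $\ell\ge v$ and there are at most $n\delta^{\ell-v}$ tuples. Otherwise $\ell\ge v-1$ and there are at most $\delta^{\ell-v+1}$ tuples. Multiplying by $O(\ell^{v+1}\eu^\ell(2\lam)^\ell)$ and summing over $\ell$ gives $O(n\lam^v+\lam^{v-1})=O(n\lam^v)$.

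For (b), we choose each vertex of $W_2'$ at the moment it first appears, in at most $n$ ways. The earliest such vertex either lies in the root or is reached along an edge of $F$. In the latter case it has at most $\delta$ choices. Put $v_2=v(W_2)$. The second coordinate of the root lies outside $W_1\cup W_2'$, in $W_2'$, or in $W_1$. The numbers of choices in these three cases are at most
\[
n\cdot\delta n^{v_2-1}\cdot\delta^{\ell-v},\qquad n\cdot n^{v_2-1}\cdot\delta^{\ell-v+1},\qquad\delta n^{v_2-1}\cdot\delta^{\ell-v+1}.
\]
Each is at most $n^{v_2}\delta^{\ell-v+1}$, and $\ell\ge v-1$. Summing over $\ell$ as before proves (b).
\end{proof}

Let $\omega(W)=n\lam^{v(W)}$ if $W$ is connected, and $\omega(W)=\lam^{v(W)-1}$ otherwise. The measure $\nu$ is invariant under permutations of $A$ and of $B$. Averaging over these in part (b), we get
\begin{equation}\label{eqMeanDiff}
\E\,\nabla_WU=O(\omega(W))\qquad(2\le|W|\le4).
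\end{equation}

Call a function $Q$ \emph{regular} if, throughout $\cD$ and for all $e\ne f$,
\[
\nabla_eQ=\log q+O(1),\qquad\nabla_e\nabla_fQ=O(n\lam^3),\qquad\sum_f|\nabla_e\nabla_fQ|=O(n^2\lam^3).
\]
The function $U$ is regular, by Lemmas~\ref{lemLocal}(a) and~\ref{lemHigher} and because $\kappa\lam^2=o(1)$. We have $n\lam^3=o(1)$ and $q(1+D+n^2\lam^3)=O(X^2\eu^{-X/2})$. So Lemma~\ref{lemPoincare} applies to every regular function, with $\bar q=O(q)$.

\subsection{Choosing the parameters}

Fix $d\in\{2,3,4\}$. Let $\cW$ consist of the connected sets $W\subseteq\cE$ with $1\le|W|\le d$. When $d=4$, include also all pairs of disjoint edges. Define $Q=\sum_{W\in\cW}\theta_WI_W$ by requiring $\E\nabla_WQ=\E\nabla_WU$ for all $W\in\cW$. Explicitly,
\begin{equation}\label{eqTheta}
\theta_W+\sum_{W'\in\cW,\ W'\supsetneq W}\theta_{W'}\,\E I_{W'\setminus W}=\E\,\nabla_WU\qquad(W\in\cW).
\end{equation}
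This system is triangular. Its unique solution is invariant under permutations of $A$ and of $B$.

Terms containing a triangle vanish on $\cD$. The number of pairs of disjoint edges in $S$ is $\binom{|S|}2$ minus the number of two-edge paths. So the measure $\nu_Q\propto\eu^Q$ on $\cD$ is an exponential random graph of order $d$, coupled only when $d=4$.

\begin{lemma}\label{lemQ}
The function $Q$ is regular, and $\E\nabla_WQ=O(\omega(W))$ for $2\le|W|\le4$.
\end{lemma}

\begin{proof}
Let $1\le|W|\le4$. There are $O(n^i)$ connected sets $W'\in\cW$ that strictly contain $W$ and have $i$ further vertices. Each has at least $\max(i,1)$ further edges, and at least $i+1$ if $W$ is disconnected. A disconnected $W'\in\cW$ can strictly contain $W$ only if $W$ is a single edge, and then there are $O(n^2)$ choices. Since $n\lam q=X\eu^{-X/2}\le1$, the bound~\eqref{eqDom} gives
\[
\sum_{W'\in\cW,\ W'\supsetneq W}\omega(W')\,\E I_{W'\setminus W}=O\big(n\lam q\,\omega(W)\big).
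\]
Downward induction in~\eqref{eqTheta}, using~\eqref{eqMeanDiff}, shows that $\theta_W=O(\omega(W))$ for $|W|\ge2$. For single edges it gives $\theta_e=\log q+O(1)$. The bound on $\E\nabla_WQ$ follows from the same display.

Now fix $F\in\cD$ and $e\in\cE$, and recall that $\lam D=1/X$. Consider the connected $W\in\cW$ with $v\ge3$ vertices that contain $e$. We count them by growing a spanning tree.
\begin{itemize}
\item There are $O(D^{v-2})$ with $W-e\subseteq F$. They contribute $O(n\lam^vD^{v-2})=O(1)$ to $\nabla_eQ(F)$.
\item For fixed $f\neq e$, there are $O(D^{v-v(\{e,f\})})$ with $f\in W$ and $W-e-f\subseteq F$. They contribute $O(n\lam^3)$ to $\nabla_e\nabla_fQ(F)$.
\item There are $O(nD^{v-3})$ such pairs $(W,f)$ in all, because some spanning tree of $W$ contains both $e$ and $f$. They contribute $O(n^2\lam^3)$ to the sum over $f$.
\end{itemize}
Pairs of disjoint edges contribute $O(nD\lam^3)=O(1)$, $O(\lam^3)$ and $O(n^2\lam^3)$ to the same three quantities.
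\end{proof}

\subsection{Comparing the two measures}

\begin{prop}\label{propTV}
We have
\[
\|\nu-\nu_Q\|_{TV}^2=O\Big(n^2(X^2q)^{d+1}+\lam+\mathbf 1_{d<4}\,X^4\eu^{-X}\Big).
\]
\end{prop}

\begin{proof}
Let $g=U-Q$, and let $\varrho\propto\eu^g$ be the density of $\nu$ with respect to $\nu_Q$. Since $U$ and $Q$ are regular, $\nabla_eg=O(1)$ on $\cD$. The Hellinger bound on total variation, followed by Lemma~\ref{lemPoincare} for $\nu_Q$, gives
\begin{align*}
\|\nu-\nu_Q\|_{TV}^2&\le1-\big(\E_{\nu_Q}\sqrt\varrho\,\big)^2=\Var_{\nu_Q}\sqrt\varrho\\
&=O\Big(q\sum_e\E_{\nu_Q}\big[\varrho\,(\eu^{\nabla_eg/2}-1)^2\big]\Big)=O\Big(q\sum_e\E(\nabla_eg)^2\Big).
\end{align*}
Lemma~\ref{lemPoincare} for $\nu$ gives
\[
\E(\nabla_Wg)^2\le(\E\nabla_Wg)^2+O(q)\sum_{f\notin W}\E(\nabla_{W+f}\,g)^2.
\]
Apply this $d$ times. Since $Q$ has degree at most $d$, we obtain
\[
q\sum_e\E(\nabla_eg)^2=O\Big(\sum_{1\le|W|\le d}q^{|W|}(\E\nabla_Wg)^2+q^{d+1}\sum_{|W|=d+1}\E(\nabla_WH)^2\Big).
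\]
By Lemma~\ref{lemHigher}(a), the last term is $O(q^{d+1}\sum_{v\le2d+2}n^v\cdot n^2\lam^{2v})=O(n^2(X^2q)^{d+1})$.

In the first sum, the terms with $W\in\cW$ vanish, so only disconnected $W$ remain. By~\eqref{eqMeanDiff} and Lemma~\ref{lemQ}, those with $j$ edges contribute $O(q^j\lam^{-2}X^{2j})$. This is $O(\lam)$ for $j\ge3$. For $j=2$ it is $O(X^4\eu^{-X})$, and this case does not arise when $d=4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMu}]
By Corollary~\ref{corMixture}, it suffices to check that the bound in Proposition~\ref{propTV} is $o(1)$. For $d=4$ it is $O(\lam X^{12}\eu^{-5X/2}+\lam)=O(\lam)$. For $d=3$ it is $O(X^{10}\eu^{-2X}+\lam+X^4\eu^{-X})$, which tends to zero if $X\to\infty$. For $d=2$ and $X\ge(\frac13+\varepsilon)\log n$, we have $n^2(X^2q)^3\le n^{-3\varepsilon/2+o(1)}$.
\end{proof}

\section{Results for $\cT(n,m)$}\label{secFixed}

For every $\lam>0$,
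\begin{equation}\label{eqTransfer}
|\cT(n,m)|=\lam^{-m}Z(\lam)\,\mu_\lam(|G|=m),
\end{equation}
and $\mu_\lam$ conditioned on $|G|=m$ is uniform on $\cT(n,m)$.

\subsection{Enumeration}

\begin{proof}[Proof of Theorem~\ref{thmCount}]
For complex $s$ with $|s|\le1/20$, we have $|X\eu^{2s}/2-X/2|\le0.06X$. So Proposition~\ref{propConv} bounds each $\Phi_r$ near this point, and Cauchy's estimate gives
\[
\partial^j\cF=\frac{n^2\lam}4\big(1+O(\eu^{-X/3}+\lam)\big)\quad(j=1,2,3),\qquad\partial\beta=O(\lam).
\]
For large $C$ this proves that the solution $\lam$ exists and is unique. It lies in the range of Theorem~\ref{thmZ}. Put $\sigma^2=\partial^2\cF(\lam)=\Theta(m)$.

Take any sequence of partitions with $|\kappa|\le n^{0.3}$. Fix a real $s$, and let $\lam'=\lam\eu^{s/\sigma}$. The estimate~\eqref{eqGauss} applies to both $\lam$ and $\lam'$ with the same cutoff $D=D(\lam)$. Since $\lam\kappa^2/\sigma=o(1)$, Taylor's theorem gives
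\[
\E_{\mu_{A,B}}\,\eu^{s(|G|-m)/\sigma}=\eu^{-sm/\sigma}\,\frac{Z_{A,B}(\lam';D)}{Z_{A,B}(\lam;D)}\longrightarrow\eu^{s^2/2}.
\]
Hence $(|G|-m)/\sigma$ converges in distribution to a standard normal variable.

Conditioning on the defect graph and applying Lemma~\ref{lemLLT}, we get $|\E_{\mu_{A,B}}\eu^{i\vartheta|G|}|\le\eu^{-\lam ab\vartheta^2/10}$ for $|\vartheta|\le\pi$. Here $\lam ab=\Theta(\sigma^2)$. Fourier inversion and dominated convergence now give
\begin{equation}\label{eqLocal}
\mu_{A,B}(|G|=m)\sim(2\pi\sigma^2)^{-1/2}.
\end{equation}
This is uniform over the partitions, as the sequence was arbitrary. By Corollary~\ref{corMixture}, the same estimate holds for $\mu_\lam$. The result follows from~\eqref{eqTransfer} and Theorem~\ref{thmZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSparse}]
Convergence was proved in Section~\ref{secDisordered}. The series $\Psi_0$ begins with $X^2/2$. The series $\Psi_1$ is divisible by $X^2$, and $\Psi_2,\Psi_3$ are divisible by $X$. Therefore
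\[
\partial^j\cG=\frac{n^2\lam}2\big(1+O(X+\lam+n^{-1})\big)\qquad(j=1,2,3).
\]
For small $c$ this gives existence and uniqueness of $\lam$. Put $\sigma^2=\partial^2\cG(\lam)=\Theta(m)$. As above, Theorem~\ref{thmZsparse} shows that $(|G|-m)/\sigma$ is asymptotically standard normal under $\mu_\lam$.

Fix any partition with $|\kappa|\le1$, and condition on the edges inside its two parts. By~\eqref{eqSparseDeg} and Lemma~\ref{lemLLT},
\[
|\E_{\mu_\lam}\eu^{i\vartheta|G|}|\le\eu^{-\lam ab\vartheta^2/10}+n\eu^{-\sqrt n}\qquad(|\vartheta|\le\pi).
\]
Fourier inversion gives $\mu_\lam(|G|=m)\sim(2\pi\sigma^2)^{-1/2}$, and~\eqref{eqTransfer} completes the proof.
\end{proof}

\subsection{Structure}

\begin{proof}[Proof of Theorem~\ref{thmStructure}]
Let $\lam$ and $\sigma$ be as in the proof of Theorem~\ref{thmCount}. The event $|G|=m$ has probability at least $1/n$, so we may condition on it in Corollary~\ref{corMixture}. By~\eqref{eqLocal}, this changes the law of the partition by $o(1)$. Given the partition and the defect graph, the crossing edges are exactly as in Step (3).

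It remains to describe the conditional law $\nu_m$ of the defect graph for a fixed partition. Under $\mu_{A,B}$, the mean and variance of $|G|$ given $F$ are
\[
\mathsf m(F)=|F|+\frac{ab\lam}{1+\lam}+\partial H(F),\qquad\mathsf v(F)=\frac{ab\lam}{(1+\lam)^2}+\partial^2H(F).
\]
By Lemma~\ref{lemLLT} and~\eqref{eqLocal}, we have $\mathsf v=\Theta(\sigma^2)$, and the density of $\nu_m$ with respect to $\nu$ is
\[
\varrho=\frac\sigma{\sqrt{\mathsf v}}\,\eu^{-(\mathsf m-m)^2/(2\mathsf v)}+o(1),
\]
uniformly on $\cD$. In particular $\varrho=O(1)$.

Lemma~\ref{lemHigher}(a) and Cauchy's estimate show that $\nabla_W\mathsf m$ and $\nabla_W\mathsf v$ are $O(n\lam^{v(W)})$ for $|W|\in\{1,2\}$. So by Lemma~\ref{lemPoincare},
\begin{equation}\label{eqVarMV}
\Var_\nu\mathsf m+\Var_\nu\mathsf v=O(n^2qX^2)=O(\sigma^2X^2\eu^{-X/2}).
\end{equation}
Thus $\mathsf v=(1+o(1))\bar{\mathsf v}$ whp, where $\bar{\mathsf v}=\E_\nu\mathsf v$.

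By symmetry there is an affine function $\mathsf m_1$ of $(|S|,|T|)$ such that $\mathsf m-\mathsf m_1$ and all its first differences have mean zero. Two applications of Lemma~\ref{lemPoincare} give
\[
\E_\nu(\mathsf m-\mathsf m_1)^2=O\big(n^2(X^2q)^2\big)=O(n)=o(\sigma^2).
\]
Hence $\varrho$ is within $o(1)$ in $L^1(\nu)$ of the bounded function
\[
\varrho_1=\frac\sigma{\sqrt{\bar{\mathsf v}}}\,\eu^{-(\mathsf m_1-m)^2/(2\bar{\mathsf v})}.
\]
By Proposition~\ref{propTV} with $d=4$, the measure $\nu_m$ is within $o(1)$ of the probability measure proportional to $\varrho_1\nu_Q$. This is a coupled exponential random graph of order $4$.

Finally, suppose $m/n^{3/2}\to\infty$. Then $X\to\infty$ and $\lam\sim4m/n^2$, and~\eqref{eqVarMV} gives $\Var_\nu\mathsf m=o(\sigma^2)$. So $\varrho$ is within $o(1)$ in $L^1(\nu)$ of a constant. That constant is $1+o(1)$, since $\E_\nu\varrho=1$. Thus $\|\nu_m-\nu\|_{TV}=o(1)$, and the last two assertions follow as in the proof of Theorem~\ref{thmMu}.
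\end{proof}

\appendix
\section{The first coefficients}\label{appCoeff}

We derive~\eqref{eqTable}. Put $a=b=x\lam^{-2}$, with $x$ fixed and $\lam\to0$. A single defect edge has weight
\[
z=\lam\Big(\frac{1+2\lam}{(1+\lam)^2}\Big)^a=\lam\eu^{-x}\Big(1+2x\lam+\big(2x^2-\tfrac72x\big)\lam^2+O(\lam^3)\Big).
\]
Since $c_1=a(a-1)z$, this gives $\phi_{1,0}$, $\phi_{1,1}$ and $\phi_{1,2}$.

Write the weight of two distinct edges as $z^2(1+J_{ef})$. Then $J_{ef}=0$ for disjoint edges on the same side. For adjacent edges, and for edges on opposite sides, $J_{ef}$ equals respectively
\begin{align*}
J'&=\Big(1+\frac{\lam^3}{(1+2\lam)^2}\Big)^a-1=x\lam+\big(\tfrac12x^2-4x\big)\lam^2+O(\lam^3),\\
J''&=\frac{(1+4\lam+2\lam^2)(1+\lam)^4}{(1+2\lam)^4}-1=4\lam^3-19\lam^4+O(\lam^5).
\end{align*}
Thus $c_2=z^2\big[-\binom a2+6\binom a3J'+\binom a2^2J''\big]$, which gives $\phi_{2,0}$ and $\phi_{2,1}$.

Write the weight of three distinct edges as $z^3(1+J_{ef})(1+J_{eg})(1+J_{fg})(1+J_{efg})$. Their contribution to $c_3/z^3$ is
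\[
J_{ef}J_{eg}+J_{ef}J_{fg}+J_{eg}J_{fg}+J_{ef}J_{eg}J_{fg}+J_{efg}(1+J_{ef})(1+J_{eg})(1+J_{fg}).
\]
We need the terms of order $\lam^{-6}$ in the total. Since $\sum_fJ_{ef}=4x^2/\lam+O(1)$, the products of two factors give $8x^6\lam^{-6}$. The products $J_{ef}J_{eg}J_{fg}$, and the monomials with a repeated edge, give $O(\lam^{-5})$. There are three kinds of nonzero $J_{efg}$.
\begin{itemize}
\item There are $\sim\frac13a^3$ triangles, with $J_{efg}=-1$.
\item There are $\sim\frac43a^4$ three-edge paths and stars, with $J_{efg}\sim-a\lam^4$.
\item There are $\sim\frac12a^5$ choices of a two-edge path and an edge on the opposite side, with $J_{efg}\sim-8\lam^4$. Indeed, their product contains six paths and two stars on four vertices that use all three edges.
\end{itemize}
Together these give $-(\frac13x^3+\frac{16}3x^5)\lam^{-6}$, and $\phi_{3,0}$ follows.

\begin{remark}\label{remCompare}
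Expanding the formula in~\cite[Theorem 2.4]{JPP}, in the arXiv version we consulted, reproduces~\eqref{eqTable} with two exceptions. It has $-\frac{31}4x^4$ in place of $-\frac{35}4x^4$ in $\phi_{2,1}$, and $9x^6$ in place of $8x^6$ in $\phi_{3,0}$. Both differences appear to come from subgraph counts in Section 10 there. The number of three-edge paths in $S\sq T$ should include a term $4|S||T|$, as $S=T=K_2$ shows. Four vertices span $24$, rather than $36$, pairs of two-edge paths that share an edge. With these changes the formulas agree. Theorem~\ref{thmInput} does not depend on those calculations.
\end{remark}

\end{document}
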